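\documentclass[reqno]{amsart}
\usepackage[left=1.25in,right=1.25in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sq}{sq}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\renewcommand{\proofname}{\bf Proof}

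\begin{document}

\title{Fourier duality and effective rank-finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the dimension of a modular tensor category explicitly in terms of its rank.
If the rank is $r$ and the Frobenius-Perron dimension has degree $n$ over $\Q$, then the logarithm of this dimension is at most $2^{r/n}(3r)^{19}$.
This makes the rank-finiteness theorem of Bruillard, Ng, Rowell and Wang effective, with a bound of the same doubly exponential type as Landau's bound for finite groups.
Consequently the modular tensor categories of any given rank can be listed by an algorithm, and so can the braided fusion categories.
For an arbitrary fusion category we obtain a bound in terms of the rank and the primes dividing the global dimension.
The proof splits the class equation by means of Fourier duality and Galois symmetry. It uses no Diophantine approximation.
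\end{abstract}

\maketitle

\section{Introduction}

A modular tensor category (MTC) carries a Fourier duality: its $S$ matrix turns the fusion of simple objects into a pointwise product \cite{Ver88}.
Liu realized this duality in quon language as a rotation on the space of 1-quons, and extended it to surfaces of any genus \cite{Liu19}.
That picture attaches two numbers to a unitary MTC $\C$.
The first is the dimension of the 1-quon space, which is the rank $r$ of $\C$.
The second is the index of the Jones-Wassermann subfactor, which is the Frobenius-Perron dimension $\FP(\C)$.
It bounds the fusion coefficients and governs the growth of the Verlinde formula with the genus.
To classify MTCs by rank, one needs to know how large the second number can be when the first is given.

Landau solved the corresponding problem for finite groups \cite{Lan03}.
The class equation writes $1$ as a sum of reciprocals of integers, and these integers can be bounded one after another.
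Thus a group with $r$ conjugacy classes has order at most $r^{2^{r-1}}$.
Etingof, Nikshych and Ostrik applied the same argument to fusion categories whose Frobenius-Perron dimension is an integer \cite[Proposition 8.38]{ENO05}; see also \cite{BR12}.

For a general MTC, the class equation is the Verlinde formula in genus zero:
\be\label{Equ:intro class}
\sum_{Y\in Irr}\frac{1}{f_Y}=1,\qquad f_Y=(S_1^Y)^{-2}.
\ee
The $f_Y$ are now algebraic integers. Landau's argument finds a term with $f_Y\leq r$ and then stops, because it says nothing about the Galois conjugates of this term.

Bruillard, Ng, Rowell and Wang proved that there are nevertheless only finitely many MTCs of each rank \cite{BNRW16}.
Jones, Morrison, Nikshych and Rowell extended this to braided fusion categories \cite{JMNR21}.
The proof in \cite{BNRW16} reduces the problem to an $S$-unit equation in many unknowns and applies a theorem of Evertse \cite{Eve84}, which rests on the subspace theorem.
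That method bounds the number of solutions but not their size, so it does not tell when a search for MTCs of rank $r$ may stop.
Modular data have been classified in small ranks \cite{NRW23}, and the growth of the dimension with the rank has been studied for Wess-Zumino-Witten and Dijkgraaf-Witten theories \cite{She26a,She26b}.
To our knowledge, no computable bound valid for all MTCs was known.

In this paper, we prove such a bound, see Theorem \ref{Thm:MTC}.
For any MTC $\C$ of rank $r$, unitary or not,
\be\label{Equ:intro main}
\log\FP(\C)\leq 2^{r/n}\,(3r)^{19},\qquad n=[\Q(\FP(\C)):\Q].
\ee
Up to a polynomial factor on the right, the case $n=1$ is Landau's bound. The estimate improves as the degree $n$ grows.
We also obtain an explicit bound for braided fusion categories, see Theorem \ref{Thm:braided}.
It follows that both classification problems can be solved by an algorithm whose input is the rank, see Corollary \ref{Cor:algorithm}.

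Ostrik asked whether there are only finitely many fusion categories of each rank \cite{Ost03}.
We do not settle this question, but we reduce it effectively to a bound on primes.
Let $\rad(\C)$ be the product of the primes dividing the norm of the global dimension.
Then any fusion category of rank $r$ satisfies
\be\label{Equ:intro fusion}
\log\FP(\C)\leq 4^{r/n}\,(4r)^{10}\,\rad(\C)^3,
\ee
see Theorem \ref{Thm:fusion}.

The proof starts from the symmetry of the $S$ matrix.
A Galois automorphism $\sigma$ moves the unit object to a simple object $U_\sigma$. By Fourier duality, the eigenvalues of fusion with $U_\sigma\otimes U_\sigma$ are the units $f_Y/\sigma(f_Y)$.
We group the terms of Equation \eqref{Equ:intro class} into \emph{sectors}, within which all ratios are rational.
The sectors are exactly the joint eigenspaces of these fusion operators.
So the sum over one sector can have a large denominator only if some unit is congruent to $1$ modulo a high prime power, see \S\ref{Sec:codegrees}.
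In an abelian field, such a congruence forces the unit to be doubly exponentially large in the exponent, see \S\ref{Sec:units}.
Hence the denominator is small, and Landau's argument runs inside the sector, see \S\ref{Sec:Landau}.
Table \ref{Table:dictionary} compares the two settings.

\begin{table}[h]
\caption{The class equation for groups and for MTCs}\label{Table:dictionary}
\begin{tabular}{|c|c|}
\hline
Finite group & MTC \\ \hline
conjugacy classes & simple objects \\ \hline
orders of centralizers & $f_Y=(S_1^Y)^{-2}$ \\ \hline
class equation & Verlinde formula in genus zero \\ \hline
the terms are Galois invariant & $f_Y/\sigma(f_Y)$ is an eigenvalue of $U_\sigma\otimes U_\sigma$ \\ \hline
all ratios are rational & ratios are rational within a sector \\ \hline
the sum is $1$ & the sum over a sector has a small denominator \\ \hline
\end{tabular}
\end{table}

The Galois symmetry of the $S$ matrix is due to de Boer and Goeree and to Coste and Gannon \cite{dBG91,CG94}.
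Ostrik used it to prove that the numbers $f_Y/\sigma(f_Y)$ are units \cite{Ost09}.
We also rely on the Cauchy theorem of \cite{BNRW16} and on the congruence property \cite{NS10,DLN15}.
In \S\ref{Sec:units}, the use of the Galois module structure of units follows an idea of Ax \cite{Ax65}, and the use of a Frobenius element follows Amoroso and Dvornicich \cite{AD00}.
The new step is the control of the sum over a sector, which replaces the subspace theorem.

\section{Galois symmetry on 1-quons}\label{Sec:Galois}

In this section, we recall the facts about the $S$ matrix that we need, and we bound the conductors of the fields generated by the numbers $(S_1^Y)^2$.

\begin{notation}
All categories are over $\mathbb{C}$. For a fusion category $\C$, we write $Irr$ for the set of simple objects, $K(\C)$ for the fusion ring, $Z(\C)$ for the Drinfeld center and $\dim\C$ for the global dimension.
Let $\PP(\C)$ be the set of rational primes dividing the norm of $\dim \C$, and let $\rad(\C)$ be their product.
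If $\C$ is spherical, then $d(X)$ denotes the quantum dimension of $X$. An MTC is a spherical braided fusion category with invertible $S$ matrix.
\end{notation}

\begin{notation}
Logarithms are natural, and $\Gal=\Gal(\overline{\Q}/\Q)$. A valuation above a prime $p$ is a valuation $v$ of $\overline{\Q}$ with $v(p)=1$.
We identify the characters of an abelian number field with primitive Dirichlet characters.
\end{notation}

\subsection{Fourier duality}

Let $\M$ be an MTC and fix $\delta$ with $\delta^2=\dim\M$.
We normalize the $S$ matrix so that $S_1^Y=d(Y)/\delta\neq0$. It is symmetric, and $S^2$ is the permutation $X\mapsto\overline{X}$.
The Verlinde formula says that the characters of $K(\M)$ are the distinct maps
\[
\chi_Y(X)=S_X^Y/S_1^Y,\qquad Y\in Irr.
\]
In the language of \cite{Liu19}, the complexified fusion ring is the 1-quon space with its convolution, and the Fourier transform diagonalizes the convolution.
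The formula for $S^2$ gives
\be\label{Equ:orthogonality}
\sum_{X\in Irr}\chi_Y(X)\chi_Y(\overline{X})=(S_1^Y)^{-2}.
\ee
Each $\sigma\in\Gal$ defines a permutation $\hat\sigma$ of $Irr$ by $\sigma\circ\chi_Y=\chi_{\hat\sigma Y}$. By Equation \eqref{Equ:orthogonality},
\be\label{Equ:permute}
\sigma(S_1^Y)^2=(S_1^{\hat\sigma Y})^2.
\ee

\begin{proposition}[\cite{dBG91,CG94}]\label{Prop:U}
Let $\sigma\in\Gal$ and $U_\sigma=\hat\sigma 1$. There is a sign $\epsilon_\sigma$ such that for all $Y\in Irr$,
\be
\chi_Y(\epsilon_\sigma U_\sigma)=\sigma(S_1^Y)/S_1^Y.
\ee
\end{proposition}

\begin{proof}
By Equation \eqref{Equ:permute}, $\sigma(S_1^1)=\epsilon_\sigma S_1^{U_\sigma}$ for some sign $\epsilon_\sigma$. Using the symmetry of $S$ twice,
\[
\sigma(S_1^Y)=\sigma(\chi_1(Y)S_1^1)=\epsilon_\sigma\chi_{U_\sigma}(Y)S_1^{U_\sigma}=\epsilon_\sigma S_Y^{U_\sigma}=\epsilon_\sigma\chi_Y(U_\sigma)S_1^Y.\qedhere
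\]
\end{proof}

\subsection{Conductors}

We use two published results. The first is from \cite{NS07} and \cite[Theorem 3.9]{BNRW16}.

\begin{theorem}[Cauchy theorem]\label{Thm:Cauchy}
Let $\C$ be a spherical fusion category and let $N$ be the order of the twist of $Z(\C)$. Then $d(X)\in\Z[e^{2\pi i/N}]$ for every object $X$, and $\PP(\C)$ is the set of primes dividing $N$.
If $\C$ is modular, then $N$ is also the order of the twist of $\C$.
\end{theorem}

The second is \cite[Theorem II]{DLN15}. Let $\mathfrak{s}=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\mathfrak{t}=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

\begin{theorem}[Congruence property]\label{Thm:congruence}
For an MTC $\M$, there is a representation $\rho$ of $SL_2(\Z)$ on $\mathbb{C}^{Irr}$ in which $\mathfrak{s}$ and $\mathfrak{t}$ act by scalar multiples of the $S$ matrix and of the twist matrix.
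It factors through $SL_2(\Z/N')$, where $N'$ is the order of $\rho(\mathfrak{t})$, and the order of the twist divides $N'$.
If $\sigma$ raises $e^{2\pi i/N'}$ to the power $a$, then $\rho(\operatorname{diag}(a,a^{-1}))$ is a signed permutation matrix for $\hat\sigma$.
\end{theorem}

\begin{proposition}\label{Prop:conductor}
Let $\M$ be an MTC of rank at most $\ell$. Then
\begin{itemize}
\item[(1)] every prime in $\PP(\M)$ is at most $2\ell+1$;
\item[(2)] for $Y\in Irr$, every character of the field $\Q((S_1^Y)^2)$ has conductor at most $(30\ell^2)^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\pi$ be an irreducible summand of $\rho$, and let $q$ be the order of $\pi(\mathfrak{t})$.
By Wohlfahrt's theorem \cite{Woh64}, $\pi$ factors through $SL_2(\Z/q)$.
So $\pi$ is a tensor product over the prime powers in $q$, and hence $\pi(\mathfrak{t})$ has an eigenvalue $\zeta$ of order exactly $q$.
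For $a\in(\Z/q)^\times$, the matrix $\mathfrak{t}$ is conjugate to $\mathfrak{t}^{a^2}$ modulo $q$, so $\zeta^{a^2}$ is an eigenvalue too.
Therefore $\sq(q)\leq\ell$, where $\sq(q)$ is the number of squares in $(\Z/q)^\times$.

The function $\sq$ is multiplicative, $\sq(p^j)=p^{j-1}(p-1)/2$ for odd $p$, and $\sq(2^j)=\max(1,2^{j-3})$.
So every prime dividing $q$ is at most $2\ell+1$. Since $N'$ is the least common multiple of the numbers $q$, Theorem \ref{Thm:Cauchy} gives (1).

The ratio $p^j/\sq(p^j)^2$ is at most $8$, $3$, $5/4$ for $p=2,3,5$, and at most $1$ for larger $p$. Thus $q\leq30\ell^2$.
So every character of the diagonal subgroup $(\Z/N')^\times$ that occurs in $\rho$ has conductor at most $30\ell^2$.

By Theorem \ref{Thm:Cauchy}, $(S_1^Y)^2\in\Q(e^{2\pi i/N'})$. By Equation \eqref{Equ:permute}, it is fixed by the stabilizer of $Y$.
Hence each character of $\Q((S_1^Y)^2)$ occurs in the permutation representation of $(\Z/N')^\times$ on $Irr$.
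By Theorem \ref{Thm:congruence}, this is the conjugation action on diagonal matrices, so it is contained in $\rho\otimes\rho^*$.
The character is therefore a quotient of two characters occurring in $\rho$, which proves (2).
\end{proof}

\section{Formal codegrees}\label{Sec:codegrees}

In this section, $\C$ is a spherical fusion category of rank $r$. We split its class equation into sectors, and we relate the denominator of the sum over a sector to congruences of units.

\subsection{The class equation}

The algebra $K(\C)\otimes\mathbb{C}$ is a finite dimensional $C^*$-algebra with $X^*=\overline{X}$.
Let $\tau$ be the coefficient of the unit object. It is a faithful positive trace, for which $Irr$ is an orthonormal basis. So
\be\label{Equ:trace}
\tau=\sum_E\frac{1}{f_E}\Tr_E
\ee
for positive numbers $f_E$, where $E$ runs over the irreducible representations.
The $f_E$ are called the \emph{formal codegrees} \cite{Ost09}.
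We have $\sum_E(\dim E)^2=r$, and evaluating at $1$ gives the class equation $\sum_E\dim E/f_E=1$.

The matrix units of the blocks, multiplied by $\sqrt{f_E}$, form another orthonormal basis. Comparing the two bases, we obtain the Schur relations on $E$:
\be\label{Equ:Schur}
\sum_{X\in Irr}Xa\overline{X}=f_E\Tr_E(a),\qquad\sum_{X\in Irr}\Tr_E(\overline{X})X=f_E.
\ee
For an MTC, Equation \eqref{Equ:orthogonality} shows that the formal codegrees are the numbers $(S_1^Y)^{-2}$.

\begin{notation}
Let $H=\FP(\C)$, and let $n$ be its degree over $\Q$.
\end{notation}

\begin{proposition}\label{Prop:basic}
The formal codegrees are algebraic integers in $[1,H]$, they are permuted by $\Gal$, and $H$ is one of them.
If $r\geq2$, then $\PP(\C)$ is not empty.
\end{proposition}

\begin{proof}
By the second Schur relation, $f_E$ is an eigenvalue of an element of $K(\C)\otimes\overline{\Z}$, and $\sigma(f_E)$ is the formal codegree of the conjugate representation.
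The class equation gives $f_E\geq1$.
By the first Schur relation, $f_E\dim E$ is an eigenvalue of $\sum_XX\overline{X}$, whose norm is at most $\sum_X\FP(X)^2=H$.
The characters $\FP$ and $d$ have formal codegrees $H$ and $\dim\C$.
If $r\geq2$, then the class equation has at least two terms, so all conjugates of $\dim\C$ exceed $1$.
\end{proof}

\subsection{Galois units}

The next proposition is Ostrik's argument from \cite{Ost09}. We keep track of the element of the fusion ring that it produces.

\begin{proposition}\label{Prop:units}
Let $E$ be an irreducible representation of $K(\C)$.
\begin{itemize}
\item[(1)] There is a simple object $Y$ of $Z(\C)$ with $S_1^Y=\pm1/f_E$.
\item[(2)] The number $f_E$ lies in $\Q(e^{2\pi i/N})$, with $N$ as in Theorem \ref{Thm:Cauchy}, and it divides $\dim\C$.
\item[(3)] For each $\sigma\in\Gal$ there is a central element $u_\sigma\in K(\C)$, independent of $E$, which acts on $E$ by the scalar
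\be
u_\sigma(E)=f_E/\sigma(f_E).
\ee
This scalar is an algebraic unit.
\end{itemize}
\end{proposition}

\begin{proof}
The center $Z(\C)$ is an MTC with $\delta=\dim\C$ \cite{Mug03}.
Let $F:Z(\C)\to\C$ be the forgetful functor and $I$ its adjoint. Then $FI(X)=\bigoplus_{V\in Irr}V\otimes X\otimes\overline{V}$ \cite[Proposition 5.4]{ENO05}.
The image of $F$ is central in $K(\C)$, so it acts on $E$ through a character $\chi_Y$. By Equation \eqref{Equ:Schur}, $\chi_Y(I(X))=f_E\Tr_E(X)$.
Summing over the simple objects $V$ of $Z(\C)$ and $X$ of $\C$,
\begin{align*}
\dim E\sum_V\chi_Y(V)\chi_Y(\overline{V})
&=\sum_V\chi_Y(V)\Tr_E(\overline{F(V)})
=\sum_X\chi_Y(I(X))\Tr_E(\overline{X})\\
&=f_E\sum_X\Tr_E(X)\Tr_E(\overline{X})=f_E^2\dim E.
\end{align*}
Now Equation \eqref{Equ:orthogonality} gives (1). Thus $\dim\C/f_E=\pm d(F(Y))$, and (2) follows from Theorem \ref{Thm:Cauchy}.

Put $u_\sigma=\epsilon_\sigma F(U_\sigma)$, where $U_\sigma$ is taken in $Z(\C)$.
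By Proposition \ref{Prop:U}, it acts on $E$ by $\sigma(S_1^Y)/S_1^Y=f_E/\sigma(f_E)$.
This is an eigenvalue of an integer matrix, so it is an algebraic integer. So is its inverse $\sigma(u_{\sigma^{-1}}(E))$.
\end{proof}

In particular, the formal codegrees generate a real abelian number field.

\subsection{Sectors}

\begin{definition}
Two irreducible representations $E,E'$ lie in the same \emph{sector} if $f_E/f_{E'}\in\Q$. Equivalently, $u_\sigma(E)=u_\sigma(E')$ for all $\sigma\in\Gal$.
The \emph{top sector} $\mathcal{K}$ is the sector of the character $\FP$. Its \emph{weight} is
\be
W=\sum_{E\in\mathcal{K}}\frac{\dim E}{f_E}.
\ee
\end{definition}

\begin{proposition}\label{Prop:size}
The top sector has at most $r/n$ elements.
\end{proposition}

\begin{proof}
The group $\Gal$ permutes the sectors. A ratio of two conjugates of $H$ is a positive unit, so it is rational only if it equals $1$.
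Thus the top sector has $n$ distinct conjugates, all of the same size.
\end{proof}

The following proposition is the main step. Its second part turns a congruence at one valuation into a congruence at all valuations above the same prime.

\begin{proposition}[Denominator of the weight]\label{Prop:denominator}
Let $v$ be a valuation above $p$. For $E\notin\mathcal{K}$, put
\[
x_E=H/f_E,\qquad k_E=\min_{\sigma\in\Gal}v\left(\frac{x_E}{\sigma(x_E)}-1\right).
\]
Then $0\leq k_E<\infty$, and the following hold.
\begin{itemize}
\item[(1)] $v(W)\geq-\sum_{E\notin\mathcal{K}}k_E$. If $p\notin\PP(\C)$, then $v(W)\geq0$.
\item[(2)] For each $E\notin\mathcal{K}$, there is a unit $w\neq1$ in $\Q(x_E)$, all of whose conjugates lie in $[H^{-2},H^2]$, such that $v'(w-1)\geq k_E$ for every valuation $v'$ above $p$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $u_\sigma(\mathcal{K})$ for the common value of $u_\sigma$ on the top sector.
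Then $x_E/\sigma(x_E)=u_\sigma(\mathcal{K})/u_\sigma(E)$ is a unit. It differs from $1$ for some $\sigma$, since $x_E\notin\Q$. So $0\leq k_E<\infty$.

(1) For each $E\notin\mathcal{K}$, choose $\sigma_E$ attaining the minimum, and define
\[
z=\prod_{E\notin\mathcal{K}}\big(u_{\sigma_E}-u_{\sigma_E}(E)\big)\in K(\C)\otimes\overline{\Z}.
\]
This element acts by zero outside $\mathcal{K}$. On every representation in $\mathcal{K}$ it acts by the same scalar
\[
\beta=\prod_{E\notin\mathcal{K}}\big(u_{\sigma_E}(\mathcal{K})-u_{\sigma_E}(E)\big),\qquad\text{and}\qquad v(\beta)=\sum_{E\notin\mathcal{K}}k_E.
\]
By Equation \eqref{Equ:trace}, $\tau(z)=\beta W$. On the other hand, $\tau(z)$ is a coefficient of $z$, so it is an algebraic integer. This proves the inequality.
If $p\notin\PP(\C)$, then $v(f_E)=0$ for all $E$ by Proposition \ref{Prop:units}(2), so $v(W)\geq0$.

(2) Put $w_\sigma=x_E/\sigma(x_E)$. It lies in $\Q(x_E)$, since this field is abelian.
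The units $y$ with $v(y-1)\geq k_E$ form a group, which contains every $w_\sigma$.
For $\gamma\in\Gal$ we have $\gamma(w_\sigma)=w_{\gamma\sigma}/w_\gamma$, so this group contains every conjugate of $w_\sigma$.
Every valuation above $p$ has the form $v\circ\gamma$. Hence we can take for $w$ any $w_\sigma\neq1$.
The bound on its conjugates follows from Proposition \ref{Prop:basic}.
\end{proof}

\begin{example}
For the Fibonacci rule $X^2=1+X$, the formal codegrees are $(5\pm\sqrt5)/2$, and each sector has one element.
If $\sigma(\sqrt5)=-\sqrt5$, then $u_\sigma=X^2$, with eigenvalues $(3\pm\sqrt5)/2$. So $\beta=\sqrt5$, and indeed $\beta W=(\sqrt5-1)/2$ is an algebraic integer.
\end{example}

\section{Congruences of units}\label{Sec:units}

In this section, we show that a unit in a real abelian field cannot be congruent to $1$ modulo a high power of $p$ unless it is very large. No categories are involved.

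\begin{notation}
Let $L$ be a real abelian number field of degree $D$ with Galois group $G$. Let $Q$ be an upper bound for the conductors of its characters. For $x\in L^\times$, put
\[
\lambda(x)=\sum_{g\in G}\log|g(x)|\,g^{-1}\in\R[G],\qquad h(x)=\max_{g\in G}\big|\log|g(x)|\big|.
\]
For a prime $p$ and a real number $k\geq0$, let $\mathcal{U}(p,k)$ be the group of units $x$ of $L$ such that $v(x-1)\geq k$ for every valuation $v$ above $p$.
\end{notation}

The group $\mathcal{U}(p,k)$ is stable under $G$. The number $h(x)$ is the sup norm of $\lambda(x)$.
For $\alpha\in\Z[G]$ we have $\lambda(x^\alpha)=\alpha\lambda(x)$, so $h(x^\alpha)\leq|\alpha|_1h(x)$, where $|\alpha|_1$ is the sum of the absolute values of the coefficients.

If $x\neq\pm1$ is a unit, then $x-x^{-1}$ is a nonzero algebraic integer, so one of its conjugates has absolute value at least $1$. Thus $2\sinh h(x)\geq1$, and
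\be\label{Equ:gap}
h(x)>1/3.
\ee
In particular, $\lambda$ maps the units onto a discrete subgroup of $\R[G]$, with kernel $\{\pm1\}$.

We first compare an arbitrary unit with a small cyclotomic unit.

\begin{lemma}\label{Lem:cyclotomic}
Let $w\neq\pm1$ be a unit of $L$. There are a unit $\xi\neq\pm1$ of $L$, a positive integer $m$ and an element $\alpha\in\Z[G]$ such that
\[
\xi^m=\pm w^\alpha,\qquad h(\xi)\leq D^2Q,\qquad m\leq\big(1+3D^3h(w)\big)^D.
\]
\end{lemma}

\begin{proof}
Choose a character $\chi$ of $G$ with $\chi(\lambda(w))\neq0$. It is nontrivial, since $w$ has norm $\pm1$.
Let $e$ be the primitive idempotent of $\Q[G]$ with $\chi(e)=1$. Then $e\Q[G]\cong\Q(\chi)$ is a field of some degree $t\leq D$.
The coefficients of $\pi=De$ are integers which are sums of $t$ roots of unity. So $|\pi|_1\leq D^2$. The sum of these coefficients is zero.

Let $\Lambda$ be the set of vectors $\lambda(x)$, with $x$ a unit, that lie in the $t$-dimensional space $e\R[G]$.
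It is a discrete $G$-stable subgroup, and it contains $\lambda(w^\pi)\neq0$.
The $\Q$-span of the $G$-orbit of $\lambda(w^\pi)$ is a nonzero vector space over the field $e\Q[G]$, so its dimension over $\Q$ is at least $t$.
Since $\Lambda$ is discrete, some $t$ vectors of this orbit form a real basis of $e\R[G]$.
They generate a subgroup $\Lambda'\subset\Lambda$ of finite index $m$.

These $t$ vectors have norm at most $A=D^2h(w)$. So each coset of $\Lambda'$ has a representative of norm at most $tA/2$.
By Equation \eqref{Equ:gap}, the balls of radius $1/6$ around the representatives are disjoint. They lie in a ball of radius $tA/2+1/6$.
Comparing volumes gives $m\leq(1+3tA)^t$, which implies the stated bound.

It remains to find a small nonzero vector in $\Lambda$.
Let $q\leq Q$ be the conductor of $\chi$, let $\zeta=e^{2\pi i/q}$, and let $L_\chi\subset L\cap\Q(\zeta)$ be the fixed field of $\ker\chi$.
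Let $\eta$ be the norm of $1-\zeta$ from $\Q(\zeta)$ to $L_\chi$. Then
\[
\chi(\lambda(\eta))=[L:L_\chi]\sum_{a\in(\Z/q)^\times}\overline{\chi(a)}\log|1-\zeta^a|\neq0,
\]
because $\chi$ is primitive, even and nontrivial, and the Dirichlet $L$-function of $\chi$ does not vanish at $1$ \cite[Corollary 4.4 and Theorem 4.9]{Was97}.
Each of the numbers $\log|1-\zeta^a|$ is at most $\log2$, and their sum is non-negative. So every partial sum has absolute value at most $q$, and $h(\eta)\leq Q$.

The quotients $g(\eta)/\eta$ are units, and the coefficients of $\pi$ sum to zero. Thus $\xi=\eta^\pi$ is a unit.
We have $0\neq\lambda(\xi)\in\Lambda$ and $h(\xi)\leq D^2Q$. Finally $m\lambda(\xi)\in\Lambda'$, so $\xi^m=\pm w^\alpha$ for some $\alpha\in\Z[G]$.
\end{proof}

\begin{lemma}\label{Lem:lifting}
Let $\xi\neq\pm1$ be a unit of $L$. If $\xi^m\in\mathcal{U}(p,k)$ for a positive integer $m$, then
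\[
k\log p\leq\log(2m)+Dp(p+1)h(\xi).
\]
\end{lemma}

\begin{proof}
Since $G$ is abelian, a single element $\phi\in G$ induces the Frobenius map on the residue fields of all primes above $p$.
Put $x=\xi^p/\phi(\xi)$. For every valuation $v$ above $p$ we have $v(x-1)>0$, and hence $v(x-1)\geq1/D$.
Moreover $\lambda(x)\neq0$, because $h(\xi^p)=ph(\xi)\neq h(\phi(\xi))$.

Choose $j$ with $D<p^j\leq Dp$, and put $y=x^{p^j}$. Then $y\neq1$ and $h(y)\leq Dp(p+1)h(\xi)$.
The binomial theorem gives $v(z^p-1)\geq\min(p\,v(z-1),\,1+v(z-1))$ for any unit $z$.
By induction,
\[
v(y-1)\geq\min(p^j/D,\,1+1/D)>1.
\]
In this range the $p$-adic logarithm is an isometry, so $v(y^m-1)=v(y-1)+v(m)$.

Now $y^m\in\mathcal{U}(p,k)$, since this group is $G$-stable and contains $\xi^m$. Thus $v(y-1)\geq k-v(m)$ for every $v$ above $p$.
Taking the norm of the nonzero algebraic integer $y-1$, we obtain
\[
p^{D(k-v(m))}\leq|N_{L/\Q}(y-1)|\leq\big(2e^{h(y)}\big)^D.
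\]
The lemma follows, since $p^{v(m)}\leq m$.
\end{proof}

\begin{theorem}\label{Thm:unit congruence}
If $w\in\mathcal{U}(p,k)$ and $w\neq\pm1$, then
\be
k\log p\leq D\log\big(1+3D^3h(w)\big)+2D^3p^2Q.
\ee
\end{theorem}

\begin{proof}
Take $\xi$, $m$ and $\alpha$ from Lemma \ref{Lem:cyclotomic}. Then $\xi^{2m}=w^{2\alpha}\in\mathcal{U}(p,k)$.
By Lemma \ref{Lem:lifting},
\[
k\log p\leq\log m+\log4+D^3p(p+1)Q.
\]
Since $D\geq2$, the last two terms add up to at most $2D^3p^2Q$.
\end{proof}

\begin{remark}
Taking the norm of $w-1$ directly gives only $k\log p\leq h(w)+\log2$. The next section needs the bound to be logarithmic in $h(w)$.
\end{remark}

\section{Landau's argument}\label{Sec:Landau}

In this section, we bound the formal codegrees in the top sector one after another.

\begin{notation}
For a nonzero algebraic number $x$, let $\|x\|$ be the geometric mean of the absolute values of its conjugates. It is multiplicative, and $\|x\|=|x|$ for $x\in\Q$.
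\end{notation}

\begin{lemma}\label{Lem:Landau}
Let $0<f_1\leq\cdots\leq f_s$ be real algebraic integers with rational ratios. Let $c_1,\ldots,c_s$ be positive integers with sum at most $r$, and put $W=\sum_jc_j/f_j$.
Suppose that $v(W)\geq-a_p$ for every prime $p$ and every valuation $v$ above $p$, where the $a_p$ are non-negative real numbers, almost all zero.
Put $M=\prod_pp^{a_p}$. Then
\be
\|f_s\|\leq(rM)^{2^{s-1}}.
\ee
\end{lemma}

\begin{proof}
Put $W_j=\sum_{i\geq j}c_i/f_i>0$. The number $f_1\cdots f_{j-1}W_j$ differs from $f_1\cdots f_{j-1}W$ by an algebraic integer.
So its valuations above $p$ are at least $-a_p$, and taking norms gives $\|f_1\cdots f_{j-1}W_j\|\geq1/M$.
On the other hand, $f_jW_j$ is a rational number in $(0,r]$. Therefore
\[
\|f_j\|\leq\frac{r}{\|W_j\|}\leq rM\,\|f_1\|\cdots\|f_{j-1}\|.
\]
By induction, $\|f_j\|\leq(rM)^{2^{j-1}}$.
\end{proof}

\begin{theorem}\label{Thm:core}
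Let $\C$ be a spherical fusion category of rank $r\geq2$, and let $n$ be the degree of $\FP(\C)$.
Put $\Pi=\sum_{p\in\PP(\C)}p^2$. Let $Q$ be an upper bound for the conductors of the characters of the fields $\Q(f_E/f_{E'})$. Then
\be
\log\FP(\C)\leq2^{r/n}\,r^8\,\Pi\,(4Q+\log\Pi).
\ee
\end{theorem}

\begin{proof}
By Proposition \ref{Prop:basic}, $\Pi\geq4$. Put $\Theta=\log H$. We may assume that $\Theta\geq1$.

Let $v$ be a valuation above $p\in\PP(\C)$, and let $E\notin\mathcal{K}$.
Each formal codegree has degree at most $r$, so $\Q(x_E)$ is a real abelian field of degree at most $r^2$.
The unit $w$ of Proposition \ref{Prop:denominator}(2) is positive, differs from $1$, and satisfies $h(w)\leq2\Theta$.
By Theorem \ref{Thm:unit congruence},
\[
k_E\log p\leq r^2\log(1+6r^6\Theta)+2r^6p^2Q\leq p^2\Big(3r^6Q+\frac{r^2}{4}\log\Theta\Big).
\]
Here we used $\log(1+6r^6\Theta)\leq\log(7r^6)+\log\Theta\leq r^4+\log\Theta$.
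There are at most $r-1$ such $E$. By Proposition \ref{Prop:denominator}(1), the weight $W$ satisfies the hypothesis of Lemma \ref{Lem:Landau} with a number $M$ for which
\be\label{Equ:M}
\log(rM)\leq r\,\Pi\Big(3r^6Q+\frac{r^2}{4}\log\Theta\Big).
\ee

Apply that lemma to the formal codegrees of the top sector, with $c_j=\dim E_j$.
Their number $s$ is at most $r/n$ by Proposition \ref{Prop:size}, and the largest is $H$.
All conjugates of $H$ are at least $1$, so $H\leq\|H\|^n$. Hence $\Theta\leq n\,2^{s-1}\log(rM)$.
By Equation \eqref{Equ:M} and $n\leq r$,
\[
\Theta\leq B+A\log\Theta,\qquad A=\frac18\,2^sr^4\Pi,\qquad B=\frac32\,2^sr^8\Pi Q.
\]
Since $\log\Theta\leq\log(2A)+\Theta/(2A)$, it follows that $\Theta\leq2B+2A\log(2A)$.
Finally $\log(2A)\leq3r+\log\Pi$, so $2A\log(2A)\leq2^sr^8\Pi(1+\log\Pi)$. The theorem follows.
\end{proof}

\section{Rank-finiteness}\label{Sec:rank}

In this section, we estimate $\Pi$ and $Q$ in three settings. Throughout, $n$ is the degree of the Frobenius-Perron dimension of the category under discussion.

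\subsection{Modular tensor categories}

\begin{proposition}\label{Prop:ell}
Let $\C$ be a spherical fusion category of rank $r$, and let $\ell\geq r$. Suppose that $\C$ is modular, or that $Z(\C)$ has rank at most $\ell$. Then
\[
\log\FP(\C)\leq2^{r/n}(3\ell)^{19}.
\]
\end{proposition}

\begin{proof}
We may assume that $r\geq2$. Let $\M$ be $\C$ in the first case and $Z(\C)$ in the second. Then $\PP(\M)=\PP(\C)$.
Each field $\Q(f_E)$ equals $\Q((S_1^Y)^2)$ for a simple object $Y$ of $\M$.
In the first case this is Equation \eqref{Equ:orthogonality}. In the second it follows from Proposition \ref{Prop:units}(1), since $\Q(f_E)=\Q(f_E^2)$ by total positivity.

A character of $\Q(f_E/f_{E'})$ is the product of a character of $\Q(f_E)$ and a character of $\Q(f_{E'})$.
By Proposition \ref{Prop:conductor}, we can take $Q=(30\ell^2)^4$, and
\[
\Pi\leq4+\sum_{i=1}^{\ell}(2i+1)^2\leq5\ell^3.
\]
Theorem \ref{Thm:core} gives $\log\FP(\C)\leq2^{r/n}\cdot25\cdot30^4\,\ell^{19}$, and $25\cdot30^4<3^{19}$.
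\end{proof}

Taking $\ell=r$, we obtain our main result.

\begin{theorem}[Effective rank-finiteness]\label{Thm:MTC}
For any MTC $\C$ of rank $r$,
\be
\log\FP(\C)\leq2^{r/n}(3r)^{19}.
\ee
\end{theorem}

For a unitary MTC, this bounds the index of the Jones-Wassermann subfactor in terms of the dimension of the 1-quon space.
It also bounds the Verlinde numbers in every genus $g\geq1$, since $\sum_Y(S_1^Y)^{2-2g}\leq r\FP(\C)^{g-1}$.
We have not tried to optimize the polynomial factor, and we do not expect the doubly exponential growth to be attained.

\subsection{Fusion categories}

Every fusion category $\C$ has a spherical double cover $\widetilde{\C}$ \cite[Remark 3.1 and Proposition 5.14]{ENO05}.
Each simple object of $\C$ has two lifts, so the rank, the global dimension and the Frobenius-Perron dimension are all doubled.

\begin{theorem}\label{Thm:fusion}
For any fusion category $\C$ of rank $r$,
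\be
\log\FP(\C)\leq4^{r/n}(4r)^{10}\rad(\C)^3.
\ee
\end{theorem}

\begin{proof}
First suppose that $\C$ is spherical and $r\geq2$.
A character of $\Q(f_E/f_{E'})$ has order $t\leq r^2$. By Proposition \ref{Prop:units}(2) and Theorem \ref{Thm:Cauchy}, its conductor involves only primes in $\PP(\C)$.
If $p^j$ is the exact power of $p$ dividing $t$, then the $p$-part of the conductor divides $p^{j+1}$ for odd $p$, and $2^{j+2}$ for $p=2$.
So we can take $Q=2r^2\rad(\C)$. Also $\Pi\leq\rad(\C)^2$. Theorem \ref{Thm:core} gives
\[
\log\FP(\C)\leq9\cdot2^{r/n}r^{10}\rad(\C)^3.
\]
In general, apply this to $\widetilde{\C}$. It has rank $2r$, the same degree $n$, and $\rad(\widetilde{\C})\leq2\rad(\C)$. Finally $9\cdot2^{10}\cdot2^3<4^{10}$.
\end{proof}

\begin{remark}
Theorem \ref{Thm:fusion} and Ocneanu rigidity show that Ostrik's question is equivalent to bounding the primes in $\PP(\C)$ in terms of the rank.
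The existence of the elements $u_\sigma$ is not enough for this.
In the ring with $X^2=1+kX$ and $k\geq1$, the element $X^2$ acts by $f_E/\sigma(f_E)$ for the nontrivial automorphism $\sigma$, while the norm $k^2+4$ of $f_E$ has unbounded prime factors as $k$ varies.
\end{remark}

\subsection{Braided fusion categories}

As in \cite{JMNR21}, we pass to the Drinfeld center and bound its rank.

\begin{theorem}\label{Thm:braided}
Let $\C$ be a braided fusion category of rank $r$, and let $b$ be the Frobenius-Perron dimension of its M\"uger center. Then
\be
\log\FP(\C)\leq4^r(7rb)^{38},\qquad b\leq r^{2^{r-1}}.
\ee
\end{theorem}

\begin{proof}
Let $\mathscr{E}$ be the M\"uger center. By Deligne's theorem \cite{Del02}, it has the fusion ring of a finite group of order $b$ with at most $r$ conjugacy classes. So Landau's bound applies to $b$.

Suppose first that $\C$ is spherical. We claim that $Z(\C)$ has rank at most $r^2b^2$.
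The categories $\C$ and $\C^{rev}$ embed in $Z(\C)$ as centralizers of each other, with intersection $\mathscr{E}$.
Let $\mathscr{D}$ be the subcategory that they generate. Its centralizer is $\mathscr{E}$.
For simple objects $X\in\C$ and $Y\in\C^{rev}$,
\[
\dim\operatorname{End}(X\otimes Y)=\sum_{a}[\overline{X}\otimes X:a]\,[Y\otimes\overline{Y}:a]\leq\sum_a\FP(a)^2=b,
\]
where $a$ runs over the simple objects of $\mathscr{E}$. Hence $\mathscr{D}$ has rank at most $r^2b$.

By \cite[Theorem 3.4]{DGNO10}, the number of indecomposable components of $Z(\C)$ as an $\mathscr{E}$-module category equals the rank of $\mathscr{D}$.
The simple objects in the component of a simple object $V$ are the summands of the objects $a\otimes V$.
Since $\dim\operatorname{End}(a\otimes V)=[\overline{a}\otimes a\otimes V:V]\leq\FP(a)^2$, there are at most $b$ of them. This proves the claim.

In general, the cover $\widetilde{\C}$ is braided and spherical of rank $2r$, and its M\"uger center has dimension $2b$.
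Apply Proposition \ref{Prop:ell} to $\widetilde{\C}$ with $\ell=16r^2b^2$.
\end{proof}

In particular, the bound is doubly exponential in $r$ for non-degenerate and slightly degenerate braided fusion categories, where $b\leq2$.

\begin{corollary}\label{Cor:algorithm}
There is an algorithm which, given $r$, terminates with a list of all MTCs of rank $r$ up to equivalence. The same holds for braided fusion categories.
\end{corollary}

\begin{proof}
Every fusion coefficient is at most $\FP(\C)^{1/2}$. So Theorems \ref{Thm:MTC} and \ref{Thm:braided} give a computable finite list of candidate fusion rings.

Fix one of them. The associators, braidings and, in the modular case, spherical structures on it are the solutions of a finite system of polynomial equations and inequations over $\Q$; see \cite{DHW13}.
Two solutions are equivalent if they differ by a relabelling and a change of bases, which is a first order condition.
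The first order theory of $\mathbb{C}$ with algebraic parameters is decidable.
Hence we can decide whether some solution is inequivalent to all those listed so far. If so, we find one with algebraic entries by enumeration and add it to the list.
By Ocneanu rigidity \cite{ENO05}, there are finitely many equivalence classes, so the process stops.
\end{proof}

\end{document}
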